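\documentclass[12pt,reqno]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\bP}{\mathbb P}\newcommand{\bT}{\mathbb T}
\newcommand{\bS}{\mathbb S}\newcommand{\cO}{\mathcal O}\newcommand{\db}{\bar\partial}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\renewcommand{\Im}{\operatorname{Im}}\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title{On the Stokes data of deformed integrable systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
When a complex integrable system is deformed in the direction of a polarisation, it acquires canonical formal torus co-ordinates near each smooth fibre. Assuming a completeness condition on the base, we prove that these series are resurgent, and that their Stokes automorphisms satisfy the Kontsevich-Soibelman wall-crossing formula. The dimension and the singular fibres are arbitrary, and no linear differential equation is used. When the general singular fibre is nodal we determine all the Stokes constants. For the mirror of the local projective plane they are the Donaldson-Thomas invariants of that threefold.
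\end{abstract}
\maketitle

\section{Introduction}

This paper concerns the geometric origin of solutions to the Riemann-Hilbert problems of Donaldson-Thomas (DT) theory \cite{Br}. Bridgeland and Masoero \cite{BM} solved these problems for the A$_2$ quiver using the monodromy of the deformed cubic oscillator, and expected their results to extend much further. One can view their equation as a device for deforming a family of elliptic curves. We show that the deformation alone forces the jumps prescribed by DT theory. This holds in every dimension, and in situations where no differential equation is available.

\subsection{Deformed integrable systems}

Let $M$ be a K\"ahler manifold of dimension $2n$ with a holomorphic symplectic form $\omega_0$. An \emph{integrable system} is a proper holomorphic map $\pi\colon M\to B$ onto a connected complex manifold, with connected fibres $F_b$, whose smooth fibres are Lagrangian. These smooth fibres are complex tori. We write $D\subset B$ for the discriminant, $B^\circ=B\setminus D$, and $M_U=\pi^{-1}(U)$. For $b\in B^\circ$ we have the periods
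\[Z_\gamma(b)=\int_\gamma\omega_0,\qquad \gamma\in H_2(M,F_b).\]
The holomorphic form $dZ_\gamma$ sends $\xi\in T_bB$ to $\int_{\partial\gamma}\iota_\xi\omega_0$. This formula defines $dZ_m$ for every $m\in H_1(F_b,\C)$.

\begin{defn}
The system is \emph{complete} if $B$ is compact, or if $B$ has a Hermitian metric and a smooth proper function $\chi\geq0$ such that
\begin{itemize}
\item[(a)] $|d\chi|$ and the trace of $i\partial\db\chi$ are bounded above;
\item[(b)] $|dZ_m|$ is bounded away from zero, uniformly in $b\in B^\circ$ and $0\neq m\in H_1(F_b,\Z)$.
\end{itemize}
A \emph{polarised deformation} is a family of smooth closed complex two-forms
\begin{equation}\label{def}
\omega_\hbar=\omega_0+\hbar\,\omega_1+\hbar^2\,d\alpha_\hbar,\qquad \omega_\hbar^{\,n+1}=0,
\end{equation}
where $\alpha_\hbar$ is holomorphic in $\hbar$ near $M\times\{0\}$, and $\omega_1/2\pi i$ restricts to a polarisation $\la-,-\ra\in H^2(F_b,\Z)$.
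\end{defn}

The kernel of $\omega_\hbar$ is the $(0,1)$ tangent bundle of a complex structure on $M$ for which $\omega_\hbar$ is holomorphic symplectic. Thus \eqref{def} describes a deformation whose periods are linear in $\hbar$. Complete systems include Lagrangian fibrations of compact hyperk\"ahler manifolds over a smooth base, Hitchin systems of coprime rank and degree, and rational elliptic surfaces with one fibre removed. We discuss them in Section \ref{ex}.

Fix $b\in B^\circ$ and put $\Lambda=H_1(F_b,\Z)$ and $V=\Lambda\otimes\C$. The algebraic torus $\bT=V/\Lambda$ has the constant symplectic form $\varpi=2\pi i\la-,-\ra$. In Section \ref{formal} we construct, over a neighbourhood $U$ of $b$, a formal map
\begin{equation}\label{w}
w=\hbar^{-1}w_{-1}+w_0+\hbar w_1+\cdots\colon M_U\to\bT,\qquad w^*\varpi=\omega_\hbar/\hbar .
\end{equation}
It is canonical up to adding constants to $w_{-1}$ and $w_0$, and $w_{-1}$ is a holomorphic function on $U$. A \emph{monomial} is an expression
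\[y=a\cdot\exp\big(s/\hbar+2\pi i\la m,w\ra\big),\qquad a\in\C^*,\quad s\in\C,\quad 0\neq m\in V,\quad \la m,\Lambda\ra\subset\Z.\]
Its \emph{central charge} is the function $Z_y=-s-2\pi i\la m,w_{-1}\ra$, and its \emph{mass} at $b$ is $|Z_y(b)|$. We scale the Poisson bracket so that $\{y,y'\}=\la m,m'\ra\,yy'$.

Each $\gamma\in H_2(M,F_b;\Z)$ with $\partial\gamma\ne0$ determines a distinguished monomial $X_\gamma$ with central charge $Z_\gamma$ (Section \ref{voros}). These play the role of Voros symbols. They multiply like the twisted characters of \cite{Br}, for the pairing $\la\gamma,\beta\ra=\la\partial\gamma,\partial\beta\ra$.

\subsection{Stokes data}

Suppose given, for each $b\in B^\circ$ and each ray $\ell\subset\C^*$, a formal sum $H_b(\ell)$ of monomials with $Z_y(b)\in\ell$. Assume that at each $b$ there are only finitely many terms below any given mass. The central charges and rays which occur are called \emph{active}. Let $\bS_b(\ell)$ be the time-one flow of $H_b(\ell)$, so that $\bS_b(\ell)^*=\exp\{H_b(\ell),-\}$. For a sector $\Delta$, let $\bS_b^c(\Delta)$ be the result of discarding the terms of mass $>c$, and applying the flows in the order in which the rays of $\Delta$ are met going clockwise.

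We call these data a \emph{wall-crossing structure} if they satisfy the Kontsevich-Soibelman formula. This says that, given $b$ and $c$, the terms of mass $\leq c$ at all points $b'$ near $b$ are found by truncating each $H_b(\ell)$ at mass $2c$, and factorising its flow according to the arguments of the $Z_y(b')$.

For $x\in F_b$ and a ray $r=\R_{>0}\, e^{i\vartheta}$, consider the Borel transform and its truncated Laplace transform
\[\hat w(\zeta)=\sum_{k\geq1}w_k(x)\frac{\zeta^{k-1}}{(k-1)!},\qquad
w_r^c(\hbar)=\frac{w_{-1}(b)}{\hbar}+w_0(x)+\int_0^{ce^{i\vartheta}}e^{-\zeta/\hbar}\,\hat w(\zeta)\,d\zeta .\]

\begin{thm}\label{one}
Every polarised deformation of a complete integrable system determines a wall-crossing structure on $B^\circ$, whose active central charges are periods of classes in $H_2(M,F_b;\Q)$. For all $b\in B^\circ$ and $x\in F_b$ the following statements hold.
\begin{itemize}
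\item[(i)] The series $\hat w$ converges near $0$, and continues analytically along every non-active ray.
\item[(ii)] It is endlessly continuable. More precisely, for each $R$ there is a finite set of sums of active central charges, such that $\hat w$ continues along every polygonal path of length $<R$ which starts at $0$ and then avoids this set.
\item[(iii)] Let non-active rays $r_1,r_2$, in clockwise order, bound a sector $\Delta$ of angle $\delta<\pi/2$. Then for every $c>0$
\[w^c_{r_2}=\bS_b^c(\Delta)\big(w^c_{r_1}\big)+O\big(e^{-c\cos(\delta)/|\hbar|}\big)\]
as $\hbar\to0$ along any ray in the interior of $\Delta$.
\end{itemize}
\end{thm}

Part (iii) is the jump condition of the Riemann-Hilbert problem, valid to every exponential order. The required asymptotics $X_\gamma\sim\xi(\gamma)\,e^{-Z_\gamma/\hbar}$ hold by construction. All constant terms $\xi$ compatible with the periods of $\omega_1$ occur (Remark \ref{const}).

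\subsection{Donaldson-Thomas invariants}

We say that a property holds at \emph{general points} of $D$ if it holds on the smooth codimension one part of $D$, outside a set which is locally contained in a nowhere dense analytic subset. A point of $D$ is \emph{nodal} if
\begin{itemize}
\item[(a)] its fibre is irreducible, and meets the critical set of $\pi$ in a connected set;
\item[(b)] near each of these critical points $\pi=(pq,b_2,\dots,b_n)$ in suitable co-ordinates;
\item[(c)] the vanishing cycle $e\in\Lambda$ is nonzero, and the anti-clockwise monodromy is $\gamma\mapsto\gamma+\la e,\gamma\ra e$.
\end{itemize}
We also write $e$ for the thimble in $H_2(M,F_b;\Z)$.

\begin{thm}\label{two}
Suppose that general points of $D$ are nodal. Then the structure of Theorem \ref{one} is the unique wall-crossing structure with the following property: near each general point of $D$ there is a $\kappa>0$ such that the terms of mass $<\kappa$ are those of $-\operatorname{Li}_2(X_{e})$ and $-\operatorname{Li}_2(X_{-e})$.

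In particular, suppose that $\Omega$ is a variation of BPS structures on the lattices $H_2(M,F_b;\Z)$, whose only active classes of small mass near these points are $\pm e$, with $\Omega(\pm e)=1$. Then for every polarised deformation
\begin{equation}\label{bps}
\bS_b(\ell)^*(X_\beta)=X_\beta\cdot\prod_{Z_\gamma(b)\in\ell}(1-X_\gamma)^{\Omega_b(\gamma)\la\gamma,\beta\ra}.
\end{equation}
\end{thm}

For the curves $y^2=x^3+ax+b$ with $a\neq0$ fixed, this gives the A$_2$ invariants of \cite{BM}. The next result concerns a Calabi-Yau threefold with a compact divisor, which has infinitely many mutually coupled active classes.

\begin{cor}\label{three}
Let $M\to\C$ be the fibrewise compactification of the function $u+v+(uv)^{-1}$ on $(\C^*)^2$, with $\omega_0=(2\pi i)^{-2}\,d\log u\wedge d\log v$. Take any deformation \eqref{def} with $\int_{F_b}\omega_1=2\pi i$. Then \eqref{bps} holds over the whole of $B^\circ$, where $\Omega_b$ denotes the DT invariants of the local projective plane at the stability condition mirror to $b$.
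\end{cor}

\begin{remark}\label{limits}
We do not bound the growth of $\hat w$ at infinity, so we do not prove that $w^c_r$ converges as $c\to\infty$. In the generality of Theorem \ref{one} no such bound exists (Example \ref{wild}). For compact $M$, and for algebraic deformations, we leave this question open. The condition at $\hbar=\infty$ in \cite{Br} has no meaning for a germ of deformation, and we do not address it.
\end{remark}

\begin{remark}
The extensions of \cite{BM} in \cite{A,Br2,BD,Mo} rely on linear differential equations on a curve, as does Nikolaev's resurgence theorem for WKB solutions \cite{N}. Tulli \cite{Tu} constructed formal Darboux co-ordinates for general Joyce structures and proved that their Borel transforms converge, leaving open their continuation and Stokes automorphisms. Stokes constants of the topological string on the local projective plane are compared with DT invariants in \cite{DK}.

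The expectation that an integrable system carries a wall-crossing structure governing its deformations is due to Gaiotto, Moore and Neitzke \cite{GMN} and to Kontsevich and Soibelman \cite{KS1}. The latter paper introduces the initial data of Theorem \ref{two}, and its Section 8.6 proposes a link with resurgence for Hitchin systems. The resurgence conjecture of \cite{KS2} runs in the opposite direction to Theorem \ref{one}, since it starts from the stability data.
\end{remark}

The proof studies the largest mass $\rho(b)$ below which the Stokes data at $b$ have the predicted form. Where it is finite, $\rho$ is locally a minimum of moduli of non-constant holomorphic functions. Thus $1/\rho$ is plurisubharmonic. We show that it is bounded near the discriminant, and then that completeness forces it to vanish. This is an analytic counterpart of the attractor flow of \cite{KS1}, in which no flow line has to be followed.

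\section{The formal co-ordinates}\label{formal}

In this section we construct the series \eqref{w}. We use Takegoshi's theorem \cite{Ta} that the higher direct images of the canonical bundle under a proper surjection from a K\"ahler manifold are torsion-free. Here these are the sheaves $R^j\pi_*\cO_M$. The way we apply it is taken from Matsushita \cite{M1,M2}.

\subsection{The formal $\db$ equation}

Identify $(0,j)$-forms for $\omega_\hbar$ with those for $\omega_0$ by projection. Then $\db_\hbar=\db+\sum_{j\ge1}\hbar^j\partial_j$ is a convergent series of first-order derivations.

\begin{lemma}\label{dbar}
Let $U\subset B$ be a polydisc, which may meet $D$.
\begin{itemize}
\item[(a)] If $f\in C^\infty(M_U)((\hbar))$ and $\db_\hbar f=0$, then $f\in\C((\hbar))$.
\item[(b)] Every $\db_\hbar$-closed formal power series $g$ of $(0,1)$-forms on $M_U$ equals $\db_\hbar f$ for some $f\in\hbar^{-1}C^\infty(M_U)[[\hbar]]$.
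\item[(c)] The form $\omega_0$ is exact in a neighbourhood of every fibre.
\end{itemize}
\end{lemma}

\begin{proof}
For $\varphi\in\cO(U)$ define a vertical vector field $v$ by $\iota_v\omega_0=d\varphi$. Expanding the kernel of $\omega_\hbar$ to first order gives $\partial_1\varphi=-(\iota_v\omega_1)^{0,1}$. This formula defines an $\cO_B$-linear map
\[J\colon\Omega^1_B\to R^1\pi_*\cO_M .\]
Over $B^\circ$ it is contraction with the polarisation, hence an isomorphism. The form $\omega_1$ has no $(0,2)$ part, so $\omega_1^{1,1}$ is $\db$-closed. The map $\beta\mapsto\pi_*\big(\beta\wedge\omega_0\wedge(\omega_1^{1,1})^{n-1}\big)$ is then a left inverse to $J$, up to a nonzero constant. This left inverse is injective over $B^\circ$, hence everywhere by torsion-freeness. So $J$ is an isomorphism.

The leading coefficient $\varphi$ of a solution in (a) lies in $\cO(U)$ and satisfies $J(d\varphi)=0$. It is therefore constant, and (a) follows by induction.

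The operator $\partial_1$ induces a derivation of square zero on $H^*(M_U,\cO)$. Over $B^\circ$ the map $\wedge^*J$ identifies it with the de Rham differential, since the two agree on functions. In (b) the class $[g_0]$ is killed by this derivation. Thus $J^{-1}[g_0]$ is closed, and equals $d\varphi$ for some $\varphi$. Hence $g\equiv\db_\hbar(\varphi/\hbar+f_0)$ modulo $\hbar$ for some smooth $f_0$, and we iterate.

The section of $R^2\pi_*\cO_M$ defined by $\bar\omega_0$ vanishes over $B^\circ$, hence everywhere. So the pull-back of $\bar\omega_0$ to a K\"ahler resolution of any subvariety of a fibre is $\db$-exact, and therefore zero. Thus $\omega_0$ vanishes on every stratum of the fibre, and its periods on the fibre vanish. This gives (c).
\end{proof}

\subsection{Normalisation}

Given a smooth primitive $\lambda$ of $\omega_0$ on $M_U$, and a family of maps $w$ to $\bT$, define one-forms
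\begin{equation}\label{sigma}
a_\hbar=-\lambda+\hbar^2\partial_\hbar(\hbar\alpha_\hbar),\qquad \sigma(w)=2\pi i\,\la\hbar^2\partial_\hbar w,dw\ra .
\end{equation}
Here $d$ acts along $M$. We have $da_\hbar=\hbar^2\partial_\hbar(\omega_\hbar/\hbar)$ and $d\sigma(w)=\hbar^2\partial_\hbar(w^*\varpi)$. We call $w$ \emph{normalised} if $\sigma(w)-a_\hbar$ is exact.

\begin{prop}\label{wexists}
Let $U\subset B^\circ$ be a small polydisc. There is a normalised series \eqref{w} such that $dw$ has type $(1,0)$ for $\omega_\hbar$, and $w_0$ induces the identity on $\Lambda$. It is unique up to translating $w_0$. Moreover
\begin{equation}\label{lead}
-2\pi i\la m,w_{-1}\ra=Z_m:=\int_m\lambda,\qquad w_0=\theta+dw_{-1}(\xi),
\end{equation}
where $\theta\colon M_U\to V_\R/\Lambda$ is an affine isomorphism on each fibre, and $\xi$ is a smooth section of $\pi^*TB$.
\end{prop}

\begin{proof}
Apply Lemma \ref{dbar} to the $(0,1)$ part of a closed $V$-valued form representing the identity of $V$. This gives a series $w$ with $dw$ of type $(1,0)$, unique up to adding an element of $\hbar^{-1}V[[\hbar]]$.

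The first two equations say that $w_{-1}$ is holomorphic on $U$, and that $\db w_0=-\partial_1w_{-1}$. Taking cohomology classes and using the formula for $J$ gives $-2\pi i\la m,dw_{-1}\ra=dZ_m$. Thus $dw_{-1}$ maps $T_bB$ isomorphically onto the subspace $V^{0,1}\subset V$ of antiholomorphic tangent vectors to $F_b$. The equation for $w_0$ now shows that its projection to $V/(\Lambda+V^{0,1})$ is a holomorphic isomorphism on $F_b$. As $V=V_\R\oplus V^{0,1}$, we obtain the second formula in \eqref{lead}.

It follows that the components of $dw$ are a basis for the $(1,0)$-forms over $C^\infty(M_U)((\hbar))$. The coefficients of $\omega_\hbar/\hbar$ in this basis are killed by $\db_\hbar$, so they are constant. Restricting to a fibre gives $\omega_\hbar/\hbar=w^*\varpi$.

Hence $\sigma(w)-a_\hbar$ is closed. Its coefficient of $\hbar^{-1}$ is pulled back from $U$, and its coefficient of $\hbar$ is $-2\pi i\,d\la w_{-1},w_1\ra$. Adding $v(\hbar)$ to $w$ changes its class by $2\pi i\la\hbar^2v'(\hbar),-\ra$. So the class can be made zero, and this determines $v$ up to a constant. The coefficient of $\hbar^0$ then gives the first formula in \eqref{lead}.
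\end{proof}

Changing $\lambda$ adds a constant to $w_{-1}$. The set of monomials, and their central charges, are therefore independent of choices.

\section{Sectorial charts}

In this section we realise the series $w$ by holomorphic maps defined for $\hbar$ in narrow sectors. A sectorial uniformisation by $(\C^*)^2$ of a similar kind appears in the work of Loray, Touzet and Voronin on neighbourhoods of elliptic curves \cite{LTV}.

\subsection{Cochains and Borel transforms}

A function of $\hbar$ on a sector has \emph{order} $>c$ if it is $O(e^{-c'/|\hbar|})$ for some $c'>c$. It is \emph{flat} if it is $O(\hbar^N)$ for all $N$. Divide the circle of directions into closed arcs by finitely many rays, called \emph{cuts}. A \emph{cochain} $f=(f^k)$ consists of holomorphic functions of polynomial growth in $1/\hbar$, on small sectors containing these arcs. Values in a Banach space are allowed. The \emph{jump} at a cut is the value on the clockwise side minus the other value. For germs $h=(h_k)$ of order $>0$ at the cuts we put
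\begin{equation}\label{F}
F_h(\zeta)=\sum_k\int h_k(t)\,e^{\zeta/t}\,\frac{dt}{t^2},
\end{equation}
integrating from $0$ along a short segment of each cut. This germ at $\zeta=0$ is well defined modulo entire functions. A jump $e^{-s/\hbar}$ contributes the simple pole $1/(s-\zeta)$.

The next lemma is the Ramis-Sibuya theorem, with attention to the radii (see \cite{LR}). We call a series \emph{Gevrey} if its Borel transform converges, and call the radius of convergence its \emph{Borel radius}.

\begin{lemma}\label{RS}
\begin{itemize}
\item[(a)] A cochain whose jumps $h$ have order $>0$ has a Laurent asymptotic expansion, with Borel transform $-F_h/2\pi i$ plus an entire function of exponential type.
\item[(b)] A flat cochain whose jumps have order $>c$ has order $>c$.
\item[(c)] The germ $F_h$ extends holomorphically to $|\zeta|\leq c$ precisely if $h$ agrees, modulo order $>c$, with the jumps of a cochain of order $>0$.
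\end{itemize}
\end{lemma}

\begin{proof}
The Cauchy integral
\begin{equation}\label{CH}
\frac1{2\pi i}\sum_k\int h_k(t)\,\frac{\hbar\,dt}{t(\hbar-t)}
\end{equation}
has jumps $h$. It differs from any other such cochain by a meromorphic germ, and expanding its kernel gives (a).

For (b), glue the $f^k$ by a partition of unity in $\arg\hbar$. The result $f$ satisfies $\db f=O(e^{-c'/|\hbar|})$ with $c'>c$. The Cauchy-Pompeiu formula gives $|\hbar^{-N}f|\leq C^{N+1}+C(N/ec')^N$. Now take $N$ to be the integer nearest to $c'/|\hbar|$.

For (c), if $h$ consists of the jumps of a cochain of order $>0$, then Cauchy's theorem shows that $F_h$ is entire. Terms of order $>c$ contribute functions holomorphic on $|\zeta|\le c$. Conversely, if a series has Borel radius $>c$, its truncated Laplace transforms along sufficiently many rays form a cochain with this expansion and with jumps of order $>c$. Subtract this cochain from \eqref{CH} and apply (b).
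\end{proof}

We need the same language for functions on the torus. Fix $b\in B^\circ$ and a direction $\vartheta$, and consider the domains in $\bT\times\C^*$ given by
\begin{equation}\label{dom}
|\hbar|<\epsilon,\qquad|\arg\hbar-\vartheta|<\epsilon,\qquad\big|\Im\big(w-w_{-1}(b)/\hbar\big)\big|<\epsilon/|\hbar| .
\end{equation}
A holomorphic function has order $>c$ at $(b,\vartheta)$ if it has this order uniformly on some such domain. This condition is open in $(b,\vartheta)$ and is preserved by differentiation. Orders add under products and Poisson brackets. Cauchy's estimates for the Fourier expansion $h=\sum_m h_m(\hbar)e^{2\pi i\la m,w\ra}$ give the following facts.
\begin{itemize}
\item[(F1)] If $h$ has polynomial growth, then $h-h_0$ has order $>0$. For each $c$ it is a finite sum of Fourier terms plus a function of order $>c$.
\item[(F2)] Such an $h$ has order $>c$ precisely if every $h_m(\hbar)\,e^{-Z_m(b)/\hbar}$ has order $>c$.
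\end{itemize}
For $h$ of order $>0$ we write $\exp(h)$ for the time-one flow of $\{h,-\}$. Hamiltonians are taken modulo functions of $\hbar$. Modulo order $>c$ these flows compose by a finite Baker-Campbell-Hausdorff formula.

\subsection{Sectorial solutions}

\begin{prop}\label{sect}
Fix $b\in B^\circ$ and $x_0\in F_b$. Let $g$ be a convergent $\db_\hbar$-closed family of $(0,1)$-forms near $F_b$. The formal solution of $\db_\hbar f=g$ which vanishes at $x_0$ is then Gevrey near $F_b$, in every $C^l$ norm. On a narrow sector about any direction it is the asymptotic expansion of a true solution, holomorphic in $\hbar$.
\end{prop}

\begin{proof}
Fix $\vartheta$ and put $\tau=e^{i\vartheta}/\hbar$. We give $M\times\C$ the complex structure whose $(0,1)$ tangent bundle is spanned by $\ker\omega_\hbar$ and $\partial/\partial\bar\hbar$.

The map $\Im(e^{-i\vartheta}w_{-1})\colon U\to V_\R$ is a local diffeomorphism. So, for small $U$ and $\arg\hbar$ near $\vartheta$, the map $w_{-1}/\hbar+\theta$ embeds $M_U$ in $\bT$, with uniformly Lipschitz inverse. Let $w^{[N]}$ be the truncation of $w$ at $\hbar^N$. By \eqref{lead} it equals $w_{-1}(\pi+\hbar\xi)/\hbar+\theta$ up to $O(\hbar)$ in $C^1$. Hence it is also an embedding, and its image contains a domain \eqref{dom}. The derivatives of its inverse grow polynomially in $\tau$. It therefore carries our complex structure to one which differs from the standard structure by $O(|\tau|^{C-N})$ in $C^2$, with $C$ independent of $N$.

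Put $y=\Im(w-w_{-1}(b)/\hbar)$ and, for large constants $K$ and $R$,
\[Q=\big(R^2+K^2|y|^2+K^2(\Im\tau)^2\big)^{1/2}-\Re\tau .\]
The closure of $\{Q<0\}$ lies in the image. There the standard Levi form of $Q$ is bounded below by a multiple of $|\tau|^{-3}$. For large $N$ and $R$ the same holds for our complex structure. So $\{Q<0\}$ is Stein, with exhaustion $|\tau|^2-\log(-Q)$. The function $\phi=-\log(1-Q)$ is $O(\log|\tau|)$, and its Levi form is bounded below by a multiple of $|\tau|^{-4}$.

H\"ormander's theorem \cite[Chapter VIII]{De} states that on a Stein manifold of dimension $d$, a $\db$-closed $(d,1)$-form $g$ has a primitive $f$ with $\int|f|^2e^{-\phi}\leq\int|g|^2e^{-\phi}$, for the metric $i\partial\db\phi$. We apply it after multiplying by $\omega_\hbar^n\wedge d\tau$ and a power of $\tau$. Together with interior elliptic estimates, it solves $\db$ equations of polynomial size on a smaller domain, with the loss of a fixed power of $\hbar$ in each $C^l$ norm.

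For large $N$ we can thus correct $w^{[N]}$ to a holomorphic embedding, and so use (F1). We can also solve $\db_\hbar f=g$ with polynomial growth and with $f(x_0)=0$. By (F1), two such solutions differ by a function of order $>0$. Lemma \ref{RS}(a) shows that they have a common Gevrey expansion, and Lemma \ref{dbar}(a) identifies it with the formal solution.
\end{proof}

A \emph{chart} at $(b,\vartheta)$ is a holomorphic map to $\bT$, defined near $F_b$ for $\hbar$ in a sector about $\vartheta$, which is normalised, pulls back $\varpi$ to $\omega_\hbar/\hbar$, and is asymptotic to $w$ with all derivatives. As above, it is an embedding whose image contains a domain \eqref{dom}.

\begin{prop}\label{charts}
Charts exist. Any two charts at $(b,\vartheta)$ differ, modulo order $>c$ for any given $c$, by a map $\exp(h)$ with $h$ of order $>0$. In particular $w$ is Gevrey.
\end{prop}

\begin{proof}
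By Proposition \ref{sect}, and the Borel-Ritt theorem for the value at $x_0$, there is a holomorphic map asymptotic to $w$. In these co-ordinates $\omega_\hbar/\hbar-\varpi$ is flat, closed and cohomologically trivial. So its constant Fourier term vanishes, and by (F1) it has a primitive of order $>0$. Moser's argument corrects the map to a symplectic one. The class of $\sigma-a_\hbar$ is now flat, and a flat translation $v(\hbar)$ removes it.

Two charts differ by a symplectic map $\mathrm{id}+u$ with $u$ flat. By (F1), after a flat translation $u$ has order $>\epsilon$ for some $\epsilon>0$. Modulo order $>2\epsilon$ it is then a symplectic vector field, hence the sum of a constant field and a Hamiltonian one. Iterating, we write the transition as $\exp(h)$ followed by a flat translation $v(\hbar)$, modulo order $>c$. A family of Hamiltonian flows changes $\sigma$ by an exact form. Since both charts are normalised, $\hbar^2v'$ has order $>c$, and so does $v$. The last claim follows from Lemma \ref{RS}(a).
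\end{proof}

\subsection{Voros symbols}\label{voros}

Take a chart $w$, a point $x$ near $F_b$, and $\gamma\in H_2(M,F_b;\Z)$. Represent $\gamma$ by a chain $\Sigma$ whose boundary is the straight loop $t\mapsto w(x)+t\,\partial\gamma$, and put
\begin{equation}\label{X}
X_\gamma(x)=\exp\Big(-\frac1\hbar\int_\Sigma\omega_\hbar\Big).
\end{equation}
This is well defined because the periods of $\varpi$ lie in $2\pi i\Z$. Moving $x$ gives $d\log X_\gamma=2\pi i\la\partial\gamma,dw\ra$. Varying $\hbar$ with $w$ fixed gives
\[\hbar^2\partial_\hbar\log X_\gamma=\int_\Sigma\omega_0+\int_{\partial\Sigma}\big(\sigma(w)-\hbar^2\partial_\hbar(\hbar\alpha_\hbar)\big)=\int_\Sigma\omega_0-\int_{\partial\Sigma}\lambda,\]
which is a constant. So if $\partial\gamma\neq0$ then $X_\gamma$ is a monomial with central charge $Z_\gamma$. Its coefficient is determined by the expansion \eqref{w}, and is therefore independent of the chart. The $\varpi$-area of a lattice triangle gives the relation $X_{\gamma+\beta}=(-1)^{\la\gamma,\beta\ra}X_\gamma X_\beta$.

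\begin{remark}\label{const}
Pulling back \eqref{def} by an $\hbar$-dependent diffeomorphism replaces the constant section $x$ by another holomorphic section of the family. This changes $w_0(x)$ by an arbitrary element of $V^{0,1}$. Hence $w_0$ identifies $\bT$ with the set of pairs consisting of a point of $F_b$ and a first-order normal displacement. This is the analogue of the abelian holonomy map of \cite{BM}. In this way we obtain every constant term $\xi$ for which $\xi(\delta)=\exp(-\int_\delta\omega_1)$ on closed classes $\delta$.
\end{remark}

\section{Propagation of Stokes data}

In this section we define the function $\rho$ and study how it varies with $b$. Throughout, $\Gamma$ is a local system of additive groups of holomorphic germs on an open subset of $B^\circ$. A \emph{$\Gamma$-polynomial} is a finite sum of monomials with central charges in $\Gamma$.

\subsection{Atlases}

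A \emph{$\Gamma$-atlas of level $c$} at $b$ is a choice of cuts, and of charts $w^k$ on the arcs between them, such that at each cut
\[w^{k+1}\equiv\exp(H_k)\circ w^k\quad\text{modulo order }>c,\]
where $H_k$ is a $\Gamma$-polynomial of order $>0$. It is a \emph{Stokes atlas} if each term of $H_k$ has mass $\leq c$ and central charge lying on the cut. The following is a truncated form of the description of stability data in \cite[Section 2]{KS2}.

\begin{lemma}\label{normal}
Every $\Gamma$-atlas of level $c$ becomes a Stokes atlas after composing its charts with flows of $\Gamma$-polynomials of order $>0$. Any two Stokes atlases of level $c$ at $b$, even for different $\Gamma$, have the same $H_k$, and the same charts modulo order $>c$.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ such that all the $H_k$ have order $>\epsilon$. A monomial $y$ at a cut can be moved to the ray through $Z_y(b)$, by composing the charts in between with $\exp(\pm y)$. Its order only increases on the way. If $y$ has order $>j\epsilon$, the move creates commutators of order $>(j+1)\epsilon$. After finitely many rounds all misplaced terms have order $>c$, and can be dropped.

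Two Stokes atlases differ by flows $\exp(f^k)$ modulo order $>c$. Choose $\epsilon$ such that the $f^k$ and both sets of transitions $H_k,H'_k$ have order $>\epsilon$. Suppose that $f$ has order $>c_1\geq\epsilon$, and put $c_2=\min(c_1+\epsilon,c)$. Modulo order $>c_2$ the jumps of $f$ are $H'_k-H_k$. Consider one Fourier mode, using (F2). By Lemma \ref{RS}(c) the function \eqref{F} for these jumps has no poles in $|\zeta|\leq c_2$. So $H_k$ and $H'_k$ have the same terms of mass $\leq c_2$. By Lemma \ref{RS}(b), $f$ has order $>c_2$. Now repeat.
\end{proof}

Define $\rho_\Gamma(b)$ to be the supremum of the levels of $\Gamma$-atlases at $b$. It is positive by Proposition \ref{charts}.

\subsection{The first obstruction}\label{window}

Suppose that $\rho_\Gamma(b)<\infty$. By Lemma \ref{normal} there is an $\epsilon>0$ smaller than every mass occurring in a Stokes atlas at $b$. Choose $c>0$ with $c<\rho_\Gamma(b)<c+\epsilon$; we may assume that $\epsilon<c$. Take a Stokes atlas of level $c$. By Proposition \ref{charts} its transitions are
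\begin{equation}\label{hk}
\exp(H_k)\circ\exp(h_k)\quad\text{modulo order }>c+\epsilon,
\end{equation}
where $H_k$ has order $>\epsilon$, and $h_k=\sum_{m\neq0}h_{k,m}(\hbar)e^{2\pi i\la m,w\ra}$ is a finite sum of order $>c$. All these order conditions persist at points $b'$ near $b$.

Let $F_m(\zeta)$ be given by \eqref{F} for the germs $h_{k,m}$. These integrals converge on the closed disc of radius $c$ about $-Z_m(b')$. The function \eqref{F} for the germs $h_{k,m}e^{-Z_m(b')/\hbar}$ is then $F_m(\zeta-Z_m(b'))$. The important point is that $F_m$ does not depend on $b'$. Call $F_m$ \emph{admissible} on a set if it extends there meromorphically, with only simple poles, at points $s$ such that $Z_m+s\in\Gamma$.

\begin{lemma}\label{crit}
Let $b'$ be near $b$ and $c\leq c'\leq c+\epsilon$. There is a $\Gamma$-atlas of level $c'$ at $b'$ precisely if each $F_m$ is admissible on the closed disc of radius $c'$ about $-Z_m(b')$.
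\end{lemma}

\begin{proof}
Suppose we compose the charts with $\exp(f^k)$, where $f$ has order $>c$. All commutators which arise have order $>c+\epsilon$, so the effect on \eqref{hk} is to add the jumps of $f$ to $h$.

If the $F_m$ are admissible, their poles in the given discs are accounted for by monomials of mass $>c$ with central charges in $\Gamma$, each placed on its own ray. By parts (b) and (c) of Lemma \ref{RS}, the rest of $h$ is removed modulo order $>c'$ by a cochain of order $>c$.

Conversely, take a $\Gamma$-atlas of level $c'$ at $b'$. By Lemma \ref{normal} we can modify it by flows of $\Gamma$-polynomials so that its charts agree with ours modulo order $>c$. Its transitions are then $\exp(H_k)\circ\exp(P_k)$, with $P_k$ a $\Gamma$-polynomial of order $>c$. Thus $h-P$ agrees with the jumps of a cochain modulo order $>c'$, and Lemma \ref{RS}(c) gives admissibility.
\end{proof}

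Call a function $\rho$ with values in $(0,\infty]$ \emph{descending} if it is continuous, and for each $b$ with $\rho(b)<\infty$ there is a monomial whose central charge satisfies
\begin{equation}\label{desc}
\rho\leq|Z|\ \text{ near }b,\qquad \rho(b)=|Z(b)| .
\end{equation}

\begin{prop}\label{descend}
The function $\rho_\Gamma$ is descending.
\end{prop}

\begin{proof}
An atlas at $b$ is an atlas at nearby points, which gives continuity where $\rho_\Gamma=\infty$. Suppose that $\rho_\Gamma(b)<\infty$. Let $r_m(z)$ be the radius of the largest open disc about $z$ on which $F_m$ is admissible. By Lemma \ref{crit},
\[\rho_\Gamma(b')=\min_m r_m(-Z_m(b'))\]
near $b$. Each $r_m$ is Lipschitz or identically infinite, so $\rho_\Gamma$ is continuous. Choose $m$ attaining the minimum at $b$. The boundary of the corresponding disc contains a point $s$ across which $F_m$ has no admissible extension. Then $r_m(z)\leq|z-s|$ for $z$ near the centre, and \eqref{desc} holds with $Z=Z_m+s$.
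\end{proof}

\subsection{A Liouville theorem}

\begin{prop}\label{liou}
Let the system be complete. A descending function $\rho$ on $B^\circ$ which is bounded away from zero near each general point of $D$ is identically $\infty$.
\end{prop}

\begin{proof}
Put $u=1/\rho$. At every point $u$ is touched from below by a plurisubharmonic function, namely $1/|Z|$ or $0$. So $u$ is plurisubharmonic. Such functions extend across analytic sets near which they are bounded above, and across all analytic sets of codimension at least two \cite{GR}. Hence $u$ extends to $B$, and is locally bounded. If $B$ is compact then $u$ is constant. Since $Z$ in \eqref{desc} is an open map, this constant is $0$.

Otherwise, let $\Box$ denote the trace of $i\partial\db$. A fixed multiple of every Fourier mode $m$ lies in $\Lambda$. So completeness gives a constant $a>0$ with $\Box|Z|^{-1}\geq2a|Z|^{-3}$ for the central charge of every monomial. Suppose that $u\not\equiv0$. For small $\eta>0$ put
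\[A=\sup_{B^\circ}\,(1-\eta\chi)u,\qquad v=\frac{A}{1-\eta\chi}\quad\text{on }\{\eta\chi<1\}.\]
The number $A$ is finite, and is bounded away from $0$ as $\eta\to0$. The bounds on $\chi$ give $\Box v\leq C\eta A^{-2}v^3\leq av^3$ for small $\eta$. We have $u\leq v$, and $u-v\to0$ along a sequence in $B^\circ$ converging to some $b_1$ with $\eta\chi(b_1)<1$.

Take a nonzero holomorphic function $\psi$ near $b_1$ which vanishes on $D$ and has $|\psi|\le1$. On a small closed ball about $b_1$ consider
\[u-v-t\,|b-b_1|^2+t'\log|\psi|,\qquad t,t'>0.\]
Its maximum is attained at a point $b_2\in B^\circ$. As $t'\to0$ with $t$ fixed, we have $b_2\to b_1$ and $u(b_2)\to v(b_1)$. Replacing $u$ by the function $1/|Z|$ which touches it at $b_2$, we still have a local maximum there. Therefore $2a\,u(b_2)^3\leq a\,v(b_2)^3+Ct$. Letting $t'$ and then $t$ tend to $0$ gives a contradiction.
\end{proof}

\section{Behaviour near the discriminant}

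In this section we bound $\rho$ from below near general points of $D$. No description of the singular fibres is needed. The idea is that the form $\sigma(w)$, which records how the charts depend on $\hbar$, extends over the singular fibre even though $w$ does not.

Near a smooth point of the divisorial part of $D$, take a polydisc $U$ with $D=\{b_1=0\}$. By Sard's theorem and properness, the critical values of $(b_2,\dots,b_n)\circ\pi$ form a nowhere dense analytic set. So at a general point we may assume that this map is a submersion on $M_U$.

\subsection{Gevrey bounds}

\begin{lemma}\label{hartogs}
Let $f\in\hbar^{-1}C^\infty(M_U)[[\hbar]]$. Suppose that $\db_\hbar f$ is Gevrey on compact subsets of $M_U$, and that $f$ is Gevrey on compact subsets of $M_{U\setminus D}$. Then, after shrinking $U$, the series $f$ is Gevrey in $L^2(M_U)$.
\end{lemma}

\begin{proof}
Multiplying by a cut-off function of $b_1$ equal to $1$ near $0$ preserves the hypotheses. So we can assume that $f$ has support in a fixed compact set in the $b_1$ direction. Write $b''=(b_2,\dots,b_n)$. The slices $b''=\text{constant}$ form a smooth family of connected non-compact complex manifolds. They carry no compactly supported holomorphic functions. The G\aa rding inequality and Rellich's lemma therefore give $\|\varphi\|_{H^1}\leq C\|\db\varphi\|_{L^2}$ on each slice, for functions with our support, uniformly for small $b''$.

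Integrate this over $b''$, and then apply the G\aa rding inequality on $M_U$ with a cut-off of width $s$ in $|b''|$. Writing $N_k(r)$ for the $H^1$ norm of $f_k$ over $|b''|<r$, we get
\[N_k(r)\leq\frac Cs\,\|\db f_k\|_{L^2(|b''|<r+s)}\leq\frac Cs\Big(C^{k+2}\,|k|!+\sum_{j\geq1}C^jN_{k-j}(r+s)\Big).\]
The second inequality uses $\db f_k=(\db_\hbar f)_k-\sum_j\partial_jf_{k-j}$. Fix $K\geq1$ and put $s=r/(2K+4)$. Induction on $k\leq K$ gives $N_k(r-(k+2)s)\leq(AK)^{k+2}$, with $A$ independent of $K$. Thus $N_K(r/2)\leq(AK)^{K+2}$, which is the Gevrey bound.
\end{proof}

By Fubini's theorem, if $f$ has Borel radius $>\kappa$ in $L^2(M_U)$, then it has Borel radius $>\kappa$ in $L^2(F_b)$ for almost every $b$, and at almost every point of $M_U$.

\subsection{The lower bound}

\begin{prop}\label{lower}
After shrinking $U$ there is a $\kappa>0$ such that a Stokes atlas of level $\kappa$ exists at every $b\in U\setminus D$. Its central charges are periods of classes in $H_2(M_{U'},F_b;\Q)$, where $U'$ is a prescribed neighbourhood of the given point of $D$.
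\end{prop}

\begin{proof}
By Lemma \ref{dbar}(c) we may assume that $\omega_0=d\lambda$ on $M_U$, with $U\subset U'$. The derivative $\partial_\hbar\omega_\hbar$ vanishes on pairs of vectors in $\ker\omega_\hbar$. So $da_\hbar$ has no $(0,2)$ part, where $a_\hbar$ is as in \eqref{sigma}. By Lemma \ref{dbar} there is a formal function $f$ on all of $M_U$ such that $a_\hbar+df$ has type $(1,0)$. Make it vanish at one point over $B^\circ$. By Proposition \ref{sect} and Lemma \ref{hartogs}, after shrinking $U$ it has Borel radius $>\kappa$ in $L^2(M_U)$, for some $\kappa>0$.

Normalise $w$ using $\lambda$. Since $\sigma(w)$ has type $(1,0)$, Lemma \ref{dbar}(a) gives $\sigma(w)=a_\hbar+df$. Let $\Gamma_\lambda$ consist of the functions $Z_m=\int_m\lambda$. The $\Gamma_\lambda$-polynomials are those which, as functions on $\bT$, do not depend on $\hbar$. We claim that $\rho_{\Gamma_\lambda}\geq\kappa$. By continuity it suffices to consider points $b$ at which $f$ has Borel radius $>\kappa$ in $L^2(F_b)$.

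Suppose that $\rho_{\Gamma_\lambda}(b)<\kappa$, and use the notation of Section \ref{window}. Write $\sigma(w^k)=a_\hbar+df^k$. We give $f$ and the $f^k$ mean zero on $F_b$, so that $f^k$ is asymptotic to $f$. If $g$ is the transition \eqref{hk}, then $\sigma(w^{k+1})-\sigma(w^k)$ is the pull-back of $\sigma(g)$. Since $H_k$ does not depend on $\hbar$, it follows that
\begin{equation}\label{fj}
f^{k+1}-f^k\equiv C_0\,\hbar^2\partial_\hbar h_k
\end{equation}
modulo order $>c+\epsilon$ and functions of $\hbar$, where $C_0\neq0$ is a universal constant. In particular these jumps have order $>c$ on $F_b$.

Truncated Laplace transforms give an $L^2(F_b)$-valued cochain with expansion $f$ and jumps of order $>\kappa$. Subtract it from $(f^k)$. The result $(\varphi^k)$ is flat, so has order $>c$ by Lemma \ref{RS}(b). Consider the functionals
\[\Phi^k_m(\varphi)=\int_{F_b}\varphi\cdot\exp\big(-2\pi i\la m,w^k-w_{-1}(b)/\hbar\ra\big)\;(w^k)^*\varpi^n .\]
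They are holomorphic in $\hbar$ and uniformly bounded on $L^2(F_b)$, and $\Phi_m^{k+1}-\Phi_m^k$ has order $>\epsilon$. On a holomorphic function, $\Phi_m^k$ returns a fixed nonzero multiple of its $m$th Fourier coefficient times $e^{-Z_m(b)/\hbar}$.

Put $c'=\min(\kappa,c+\epsilon)$. By \eqref{fj}, the jumps of the scalar cochain $\Phi_m^k(\varphi^k)$ are, modulo order $>c'$, a nonzero multiple of
\[\hbar^2h'_{k,m}(\hbar)\,e^{-Z_m(b)/\hbar}.\]
Integration by parts shows that replacing $h_{k,m}$ by $\hbar^2h'_{k,m}$ multiplies $F_m$ by $\zeta$, modulo entire functions. By Lemma \ref{RS}(c), $\zeta F_m(\zeta)$ is therefore holomorphic on the closed disc of radius $c'$ about $-Z_m(b)$. So $F_m$ has at worst a simple pole at $0$ on this disc, and is admissible for $\Gamma_\lambda$. Lemma \ref{crit} gives an atlas of level $c'>\rho_{\Gamma_\lambda}(b)$. This contradiction proves the claim.

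Apply the claim to $\lambda$, and to the primitives obtained by adding to $\lambda$ the elements of a basis of $H^1(M_U,\C)$, which we may assume finite. Shrink $U$ and $\kappa$ accordingly. By Lemma \ref{normal}, each central charge of the Stokes atlas equals $\int_m\lambda$ for all these primitives. Hence $m$ bounds a rational chain in $M_{U'}$, and the central charge is the period of this chain.
\end{proof}

\section{The proof of Theorem \ref{one}}

In this section we combine the previous results and translate them into statements about the Borel plane.

\subsection{The wall-crossing structure}

Let $\Gamma$ consist of the periods of classes in $H_2(M,F_b;\Q)$. Propositions \ref{descend}, \ref{liou} and \ref{lower} show that $\rho_\Gamma\equiv\infty$. So Stokes atlases of every level exist at every $b\in B^\circ$. By Lemma \ref{normal} their transitions are the truncations of well-defined formal sums $H_b(\ell)$.

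A Stokes atlas of level $2c$ at $b$ is an atlas of this level at nearby points $b'$. Factorise each transition according to the arguments of the $Z_y(b')$, and insert the intermediate charts. After truncation this is a Stokes atlas of level $c$ at $b'$. Its uniqueness is the wall-crossing formula.

\subsection{Borel sums}

Take a Stokes atlas of level $c$ and a non-active ray $r$ of argument $\vartheta$. Choose $\eta>0$ so that no ray carrying a nonzero $H_k$ lies within angle $2\eta$ of $r$. For each direction within angle $\pi/2+\eta$ of $r$, compose the chart with the flows $\exp(\pm H_k)$ which undo the transitions between $r$ and this direction. The rays of these $H_k$ make angles $<\pi/2$ with the direction, so the flows have order $>0$ there. Leave the other charts unchanged, and evaluate at $x$.

We obtain a cochain $w_r$ with expansion $w(x)$. Its jumps $h_k$ have order $>c$, except on cuts making an angle at least $\pi/2+\eta$ with $r$. Therefore \eqref{F} converges near the segment $[0,ce^{i\vartheta}]$. Since $c$ is arbitrary, Lemma \ref{RS}(a) gives part (i).

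Integrate $e^{-\zeta/\hbar}F_h(\zeta)$ along this segment and compare with \eqref{CH}. Up to sign, the difference $w_r-w_r^c$ is
\[\frac{e^{-ce^{i\vartheta}/\hbar}}{2\pi i}\sum_k\int h_k(t)\,e^{ce^{i\vartheta}/t}\,\frac{\hbar\,dt}{t(\hbar-t)},\]
plus the tail of the Laplace transform of an entire function of exponential type. Along a ray making an acute angle with $r$ both terms are $O(|e^{-ce^{i\vartheta}/\hbar}|)$; if this ray is a cut we first move the cut slightly. By construction $w_{r_2}=\bS_b^c(\Delta)(w_{r_1})$ on $\Delta$, and $\bS^c_b(\Delta)$ has bounded derivative. This proves part (iii).

\subsection{Endless continuation}

Take a Stokes atlas of level $2R$. For a product $y$ of monomials, with total central charge $z$ at $b$, and a ray $r$, put
\[I(y,r;\zeta)=\int_r y\big(w^k(x,t),t\big)\,e^{\zeta/t}\,\frac{dt}{t^2},\]
where $w^k$ is the chart on the arc containing $r$, and we integrate over a short initial segment. This is holomorphic on the half-plane $\Re((z-\zeta)/t)>0$, $t\in r$. Rotating $r$ within an arc changes $I$ by an entire function. Rotating it across a cut $\ell$ adds a function holomorphic for $|\zeta-z|\leq2R$, and finitely many terms $I(yy',\ell;\zeta)$. Here the central charge $z'$ of $y'$ is a non-empty sum of active central charges on $\ell$.

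By Lemma \ref{RS}(a), each component of $\hat w$ is a finite sum of such integrals with $z\in r$, plus a function holomorphic for $|\zeta|\leq2R$. Move $\zeta$ along the path, and in each term keep $r$ pointing along $z-\zeta$. Once $|z-\zeta|\geq R$, stop rotating $r$, since the half-plane then contains the rest of the path. The holomorphic remainders are created only when $|z-\zeta|<R$, so they too are defined along the rest of the path.

When a new term is created we have $|z+z'-\zeta|=|z-\zeta|+|z'|$. At other times this distance changes no faster than $\zeta$ moves. So a term which is still being rotated has $z$ equal to a sum of active central charges of total mass at most $2R$. There are finitely many such sums, and the number of generations of terms is bounded. If the polygonal path avoids these sums, each rotation is defined and crosses the cuts finitely often. This proves part (ii). \qed

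\section{Nodal fibres and Donaldson-Thomas invariants}

In this section we compute the terms of small mass near a nodal fibre, and deduce Theorem \ref{two} and Corollary \ref{three}. As in the solution of the A$_1$ problem in \cite{Br}, the answer comes from the gamma function.

\subsection{The local calculation}

\begin{prop}\label{node}
Near a nodal point there is a $\kappa>0$ such that the terms of mass $<\kappa$ in the $H_b(\ell)$ are those of $-\operatorname{Li}_2(X_{\pm e})$.
\end{prop}

\begin{proof}
Let $E$ be the singular fibre and $C$ its singular locus. Orient $e$ by $\arg p$, and put $\eta=2\pi i\hbar$. Up to homotopy $M_U$ is obtained from $F_b$ by attaching a disc bundle over $C$, so $H_2(M_U,F_b;\Z)=\Z e$. Since $\partial e\neq0$, the restriction $H^2(M_U,\C)\to H^2(F_b,\C)$ is injective.

By the Picard-Lefschetz formula and the definition of a nodal point, $\la e,\gamma\ra$ counts the passages of a loop $\gamma$ from the branch $q=0$ to the branch $p=0$. This is a primitive class in $H^1(M_U,\Z)$. By Proposition \ref{lower}, the terms of small mass are thus multiples of the $X_e^j$ with $j\in\Z$. On the cyclic cover defined by this class, $E$ becomes a chain of components. We number its singular sets $C_k$ so that the component between $C_{k-1}$ and $C_k$ is the branch $q=0$ at $C_k$.

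\emph{Step 1: the function $z=-\hbar\log X_e$.} By Lemma \ref{dbar}, $z$ extends to a formal holomorphic function on the cover. It decreases by $\eta$ under the deck transformation $C_k\mapsto C_{k+1}$. By Lemma \ref{hartogs} and Cauchy's formula it is Gevrey in local holomorphic co-ordinates on the total space of the deformation. Its leading term $Z_e$ vanishes on $D$. The zero is simple, since otherwise the closed Hamiltonian orbits of $Z_e$, which represent $e$, would become arbitrarily short near a smooth point of $E$.

Near a point of $C$, choose the branch of $z$ which by \eqref{X} is the $\omega_\hbar$-area of the small disc bounded by a Hamiltonian orbit of $z$. This identity of formal series holds off $E$, hence everywhere. The Morse lemma with parameters gives new co-ordinates with $z=pq+\varphi$, where $\varphi=O(\hbar)$ is independent of $p$ and $q$. These co-ordinates are Gevrey, as we see by applying the lemma to truncated Laplace transforms and using Lemma \ref{RS}(a). If $\varphi=O(\hbar^j)$, then the Hamiltonian field is $O(\hbar^j)$ along $p=q=0$. The orbits starting there enclose area $O(\hbar^{2j})$, so $\varphi=O(\hbar^{2j})$. Hence $\varphi=0$. Thus we can write
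\[z+k\eta=pq\quad\text{near each point of }C_k .\]

\emph{Step 2: the conjugate co-ordinate.} Stirling's series
\[G(z)=\Big(\frac z\eta-\frac12\Big)\log z-\frac z\eta+\sum_{j\geq1}\frac{B_{2j}}{2j(2j-1)}\Big(\frac\eta z\Big)^{2j-1}\]
satisfies $G(z+\eta)=G(z)+\log z$. Cover $E$ by small balls in $M$, and work over one of two slit regions covering $U\setminus D$, with a branch of $\log Z_e$. On a ball meeting $C_k$ put
\[\psi_i=\log p+G(z+k\eta)=-\log q+G\big(z+(k+1)\eta\big).\]
On a ball meeting only the smooth part of the component between $C_{k-1}$ and $C_k$ put $\psi_i=G(z+k\eta)$. These expressions are invariant under deck transformations. Their differences are logarithms of Gevrey units $g_{ij}$, which are holomorphic across $E$.

The Chern class of $(g_{ij})$ vanishes on $F_b$, because $d\log g_{ij}=d\psi_i-d\psi_j$ there. So it vanishes in $H^2(M_U,\C)$. A partition of unity then gives smooth Gevrey functions $s_i$ with $s_i-s_j=\log g_{ij}$, up to constants independent of $\hbar$. By Lemma \ref{dbar} there is a formal function $f$ on $M_U$ with $\db_\hbar f=\db_\hbar s_i$.

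The forms $d(\psi_i-s_i+f)$ patch to a closed form of type $(1,0)$. Its periods are independent of $\hbar$, and its period on $e$ is $2\pi i$. By Lemma \ref{dbar}(a),
\begin{equation}\label{stir}
2\pi i\la m,w\ra=\psi_i-s_i+f+K(\hbar)
\end{equation}
for some $m\in V$ with $\la m,e\ra=1$, and some constant series $K$. All of $w$, $\psi_i$ and $s_i$ are Gevrey off $E$ over $B^\circ$. So, if $f$ is made to vanish at one point there, $K$ is Gevrey and Lemma \ref{hartogs} applies to $f$. Hence there is a $\kappa>0$ such that $2\pi i\la m,w\ra-G(z)$ has Borel radius $>\kappa$ at almost every point near a chosen smooth point of $E$.

\emph{Step 3: the jumps.} Put $y=z/\eta$, so that $X_e=e^{-2\pi iy}$, and
\[\mu(y)=\log\Gamma(y)-(y-\tfrac12)\log y+y-\tfrac12\log2\pi .\]
The divergent part of $G$ is the expansion of the cochain given by $\mu(y)$ for $\Re y\geq0$ and $-\mu(-y)$ for $\Re y\leq0$. Here we substitute truncated Laplace transforms for $z$. By the reflection formula, and after decreasing $\kappa$, its jumps modulo order $>\kappa$ are $\mp\log(1-X_{\pm e})$ on the rays through $\pm Z_e$. These are exactly the jumps of $2\pi i\la m,w\ra$ under the flows of $-\operatorname{Li}_2(X_{\pm e})$.

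The jumps of the Stokes atlas of level $\kappa$ differ from these by a sum $\sum d_jX_e^j$ over $0<|jZ_e|\leq\kappa$. If some $d_j\neq0$, take one with $|j|$ minimal. Then \eqref{F} is unbounded as $\zeta$ approaches $jZ_e$ radially, contradicting Step 2. This proves the result for almost every $b$. The coefficients are locally constant by the wall-crossing formula, so it holds for all $b$.
\end{proof}

\subsection{Uniqueness}

\begin{proof}[Proof of Theorem \ref{two}]
By Proposition \ref{node} the structure of Theorem \ref{one} has the stated property. Given two such structures, let $\rho(b)$ be the least mass at which they differ, or $\infty$ if there is none. Suppose that $\rho(b)<\infty$, and let $y_1,\dots,y_k$ be the terms of this mass in the difference. They are central modulo terms of greater mass. So after refactorising at a nearby point $b'$, the two structures differ by these same monomials, together with terms whose mass exceeds $\rho(b)$ by a fixed amount. Thus $\rho(b')=\min_j|Z_{y_j}(b')|$. The wall-crossing formula also gives continuity where $\rho=\infty$. Hence $\rho$ is descending, and Proposition \ref{liou} shows that it is identically $\infty$.

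The substitution of $X_\gamma$ for the twisted character of $\gamma$ respects products, brackets and central charges. So a variation of BPS structures gives a wall-crossing structure
\[H_b(\ell)=-\sum_{Z_\gamma(b)\in\ell}\Omega_b(\gamma)\operatorname{Li}_2(X_\gamma),\]
where classes with $\partial\gamma=0$ are omitted. The finiteness condition follows from the support property. Uniqueness now gives \eqref{bps}.
\end{proof}

\subsection{The local projective plane}

\begin{proof}[Proof of Corollary \ref{three}]
The surface $M$ is a rational elliptic surface with a fibre of type $I_9$ removed, and is complete by Example \ref{res}. It has three nodal fibres, over the points $b^3=27$. The lattice $H_2(M,F_0;\Z)$ is freely generated by the thimbles $e_1,e_2,e_3$ over the straight paths from $0$. We orient them so that $Z_{e_j}(0)=\frac13$; the sum of their periods is identically $1$.

We use the following facts. By \cite[Theorem 4]{BaM} the universal cover of $B^\circ$ maps equivariantly to the space of stability conditions of the local projective plane, with central charges given by these periods. At $b=0$ the heart consists of the representations of the McKay quiver of $\C^3/\mu_3$ with its relations, and the vertex simples $E_j$ have classes $e_j$. The DT invariants of these stability conditions satisfy the wall-crossing formula, and are invariant under monodromy; see \cite{BDLP}. The Euler form, with the sign appropriate to our ordering of the flows, agrees with $\la-,-\ra$, since both are read off from the monodromies $\gamma\mapsto\gamma+\la e_j,\gamma\ra e_j$.

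It remains to check the condition of Theorem \ref{two}, and by symmetry we can work near $b=3$. Along the segment $[0,3]$ the period $Z_{e_1}$ decreases from $\frac13$ to $0$. The periods $Z_{e_2}$ and $Z_{e_3}$ are complex conjugate there, so they have real part at least $\frac13$. Hence the heart corresponding to the right half-plane does not change along the segment.

As $b$ goes once around a small circle about $3$, this heart is either unchanged or is replaced by its simple tilt at $E_1$. Every class in it is then a non-negative combination of $\pm e_1$, $e_2+k_2e_1$ and $e_3+k_3e_1$, for one choice of sign and of $k_j\in\{0,3\}$. The first of these has $\Re Z\geq0$, and the other two have $\Re Z>\frac14$. So a semistable object of mass $<\frac14$ is, up to shift, a sum of copies of the spherical object $E_1$. These contribute $\Omega(\pm e_1)=1$, and $\Omega(ke_1)=0$ for $|k|>1$.
\end{proof}

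\section{Examples}\label{ex}

In this section we list some systems to which the theorems apply, and show that Theorem \ref{one} cannot be strengthened to Borel summability.

A holomorphic family of symplectic manifolds can be smoothly trivialised near its central fibre so that the curves $\{x\}\times\C$ are holomorphic, by patching local trivialisations. The forms $\omega_\hbar$ then depend holomorphically on $\hbar$. Suppose that their class is linear in $\hbar$, and that $M$ retracts smoothly onto a compact submanifold with boundary. A continuous right inverse for $d$ on this submanifold, together with the homotopy formula, puts the family in the form \eqref{def}.

\begin{example}
Let $M$ be an irreducible compact hyperk\"ahler manifold, with a Lagrangian fibration over a smooth base. The restriction $H^2(M,\C)\to H^2(F_b,\C)$ has rank one \cite{M3}. So every line in the period quadric through $[\omega_0]$ which leaves the kernel of this map gives a polarised deformation, after rescaling $\hbar$. Theorem \ref{one} applies whatever the singular fibres. Theorem \ref{two} applies, for instance, to K3 surfaces with $24$ nodal fibres.
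\end{example}

\begin{example}
Condition (b) in the definition of completeness always holds over compact subsets of $B$. Indeed, the Hamiltonian field of the covector $dZ_m(b)$ has non-constant orbits of period one on $F_b$, so it cannot be small in $C^1$ \cite{Y}. Suppose that $\C^*$ acts on $M$, with weight one on $\omega_0$ and positive weights on $B=\C^n$. Take a metric for which lengths are homogeneous of degree one outside a compact set, and let $\chi$ be the logarithm of a homogeneous norm there. This shows that the system is complete. Hitchin systems of coprime rank and degree are of this kind.
\end{example}

\begin{example}\label{res}
Let $M$ be a rational elliptic surface with a section, with the fibre over $b=\infty$ removed. Then $\omega_0$ is $db/b$ times a local generator of the Hodge bundle at $\infty$. The nonzero periods of such a generator are bounded away from zero. So the system is complete for the metric $|db|^2/(1+|b|^2)$, with $\chi=\log(1+|b|^2)$. The surface of Corollary \ref{three} is obtained by blowing up three boundary points of a toric surface. Moving one of these points by the factor $\exp(\pm4\pi^2\hbar)$, with the appropriate sign, gives a deformation of the required kind.
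\end{example}

\begin{example}\label{wild}
Let $\varphi$ be any entire function. On $M=\C\times(\R/\Z)^2$ put
\[\omega_\hbar=2\pi i\Big(db\wedge(d\theta_2-i\,d\theta_1)+\hbar\,d\theta_1\wedge d\theta_2+\hbar\,\varphi(b)\,e^{2\pi i\theta_1}\,db\wedge d\theta_1\Big).\]
This is a polarised deformation of a complete system, and
\[w=\Big(\frac b\hbar+\theta_1,\ \ \frac{ib}\hbar+\theta_2+e^{2\pi i\theta_1}\sum_{k\geq0}\Big(\frac\hbar{2\pi i}\Big)^{k+1}\varphi^{(k)}(b)\Big).\]
The Borel transform of the sum is $\varphi(b+\zeta/2\pi i)/2\pi i$. It is entire, as Theorem \ref{two} predicts when $D$ is empty, but its growth is arbitrary.
\end{example}

\begin{thebibliography}{99}
\bibitem{A} D. Allegretti, Stability conditions, cluster varieties, and Riemann-Hilbert problems from surfaces, arXiv:1912.05938.
\bibitem{BaM} A. Bayer and E. Macr\`i, The space of stability conditions on the local projective plane, Duke Math. J. 160 (2011).
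\bibitem{BDLP} P. Bousseau, P. Descombes, B. Le Floch and B. Pioline, BPS dendroscopy on local $\bP^2$, Comm. Math. Phys. 405 (2024), arXiv:2210.10712.
\bibitem{Br} T. Bridgeland, Riemann-Hilbert problems from Donaldson-Thomas theory, Invent. Math. 216 (2019), 69--124.
\bibitem{Br2} T. Bridgeland, Joyce structures on spaces of quadratic differentials, Geom. Topol. 29 (2025).
\bibitem{BD} T. Bridgeland and F. Del Monte, Joyce structures and poles of Painlev\'e equations, arXiv:2505.03429.
\bibitem{BM} T. Bridgeland, with an appendix by D. Masoero, On the monodromy of the deformed cubic oscillator, arXiv:2006.10648.
\bibitem{De} J.-P. Demailly, Complex analytic and differential geometry, online book (2012).
\bibitem{DK} S. Douaud and A.-K. Kashani-Poor, The non-perturbative topological string: from resurgence to wall-crossing of DT invariants, arXiv:2604.19731.
\bibitem{GMN} D. Gaiotto, G. Moore and A. Neitzke, Four-dimensional wall-crossing via three-dimensional field theory, Comm. Math. Phys. 299 (2010), 163--224.
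\bibitem{GR} H. Grauert and R. Remmert, Plurisubharmonische Funktionen in komplexen R\"aumen, Math. Z. 65 (1956).
\bibitem{KS1} M. Kontsevich and Y. Soibelman, Wall-crossing structures in Donaldson-Thomas invariants, integrable systems and mirror symmetry, arXiv:1303.3253.
\bibitem{KS2} M. Kontsevich and Y. Soibelman, Analyticity and resurgence in wall-crossing formulas, arXiv:2005.10651.
\bibitem{LR} M. Loday-Richaud, Divergent series, summability and resurgence II, Lecture Notes in Math. 2154, Springer (2016).
\bibitem{LTV} F. Loray, F. Touzet and S. Voronin, Two dimensional neighborhoods of elliptic curves: analytic classification in the torsion case, preprint (2019).
\bibitem{M1} D. Matsushita, Equidimensionality of complex Lagrangian fibrations, arXiv:math/9911166.
\bibitem{M2} D. Matsushita, Higher direct images of Lagrangian fibrations, arXiv:math/0010283.
\bibitem{M3} D. Matsushita, On deformations of Lagrangian fibrations, arXiv:0903.2098.
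\bibitem{Mo} T. Moy, Joyce structures from quadratic differentials on the sphere, arXiv:2509.05275.
\bibitem{N} N. Nikolaev, Geometry and resurgence of WKB solutions of Schr\"odinger equations, arXiv:2410.17224.
\bibitem{Ta} K. Takegoshi, Higher direct images of canonical sheaves tensorized with semi-positive vector bundles by proper K\"ahler morphisms, Math. Ann. 303 (1995).
\bibitem{Tu} I. Tulli, Towards resurgence of Joyce structures, arXiv:2602.08805.
\bibitem{Y} J. Yorke, Periods of periodic solutions and the Lipschitz constant, Proc. Amer. Math. Soc. 22 (1969).
\end{thebibliography}

\end{document}
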